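\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\title[A Hodge index theorem for category $\OO$]{A Hodge index theorem for Gelfand-Kirillov subquotients of category $\OO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Goldie rank polynomial of every primitive ideal of a semisimple Lie algebra satisfies the Alexandrov-Fenchel inequalities, and so is Lorentzian. We also prove that the character of every simple highest weight module is a log-concave function of the highest weight in its translation family. The proofs use Bridgeland stability conditions. We extend Nandakumar's real variation of stability conditions on the Gelfand-Kirillov subquotients of category $\OO$ holomorphically over half-planes, show that the resulting families can be differentiated, and apply a maximum principle to their semistable objects.
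\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we show that the growth of a simple highest weight module obeys the same inequalities as the volume of an ample divisor on an irreducible projective variety.

Let $L$ be a simple module in the principal block $\OO_0$ of a semisimple Lie algebra. The Bernstein degrees of the translates of $L$, and the Goldie ranks of their annihilators, are given up to constants by a single homogeneous polynomial $p_L$ (Joseph, \cite{J1}). This polynomial is a positive combination of volume polynomials of components of a Springer fiber, one for each component of the associated variety of $L$ (see \cite{J2}, \cite{Ho}, \cite{CG}). If the associated variety is irreducible, the Hodge index theorem therefore gives the Alexandrov-Fenchel inequalities for $p_L$. But associated varieties can be reducible, even in type $A$ (Tanisaki, \cite{Ta}; Williamson, \cite{Wi}), and their multiplicities are not known in general. Positive combinations of these volume polynomials fail the inequalities already for $\mathfrak{sl}_4$. We prove that the combinations coming from simple modules never do. This gives a new instance of the log-concavity predicted in Okounkov's essay \cite{Ok}, with simplicity of a module replacing irreducibility of a variety.

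The polynomials $p_L$ are also central charges. Anno, Bezrukavnikov and Mirkovi\'c introduced real variations of stability conditions in \cite{ABM}, and suggested that these should extend to holomorphic families of Bridgeland stability conditions. Nandakumar showed in \cite{N} that the $p_L$ define a real variation on each Gelfand-Kirillov subquotient of $\OO_0$. The Bridgeland stability conditions obtained in these two papers stay near the real locus, or have a non-holomorphic central charge. Our inequalities are local statements at real points, but we deduce them from the existence of holomorphic families on whole half-planes.

\subsection{The main results}
Let $C$ be the open dominant chamber. For a homogeneous polynomial $p$ of degree $a$, write $p(\lambda_1,\dots,\lambda_a)$ for its polarization. Precise statements are in Section \ref{mainres}.

\medskip
\textbf{Main Theorem:} Let $L\in\OO_0$ be simple, and let $a=\deg p_L$.
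\begin{itemize}
\item If $a\geq2$, then for all $\lambda,\mu,\nu_3,\dots,\nu_a\in C$,
$$p_L(\lambda,\lambda,\nu_3,\dots,\nu_a)\,p_L(\mu,\mu,\nu_3,\dots,\nu_a)\leq p_L(\lambda,\mu,\nu_3,\dots,\nu_a)^2.$$
In the coordinates given by the simple coroots, $p_L$ is Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}.
\item The character of the translate of $L$ to $\lambda$, evaluated at any real point in its domain of convergence, is a log-concave function of $\lambda$.
\item The central charge on each Gelfand-Kirillov subquotient, and its iterated derivatives in dominant directions, lift to holomorphic families of Bridgeland stability conditions on generic half-planes in $\mathfrak h^*_\RR+iC$.
\end{itemize}

\subsection{Proof of main results}
In Section \ref{maxsec} we show that the supremum of $\im (Y'(E)/Y(E))$ over the semistable objects $E$ of a holomorphic family is subharmonic. In Section \ref{families} we construct families on $D^b(\OO_0)$ by gluing, in a limit where the masses of the Verma modules are far apart. The maximum principle carries them to the opposite limit, where the subquotients split off. In Section \ref{proofs} we show that phases decrease in every dominant direction, that this allows the family to be differentiated, and that the inequalities follow.

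Several ideas are borrowed. The monotonicity of phases is an infinitesimal form of the Bayer property of Li \cite{Li}. The induction on stable factors in Lemma \ref{max} adapts an argument of Bayer, Macr\`i and Stellari \cite{BMS}. Gluing follows \cite{BBD}, \cite{Ma} and \cite{CP}. Quotients by objects of vanishing mass are studied in \cite{BPPW} and \cite{HLJR}. The scheme of Section \ref{proofs} is a categorical version of G\aa rding's argument for hyperbolic polynomials \cite{Ga}.

\section{Statement of main results}

\subsection{Characters and leading coefficients}
Put $V=\mathfrak h^*_\RR$ and $\DD=D^b(\OO_0)$. For $w\in W$, let $\Delta_w$ and $L_w$ be the Verma module and the simple module of highest weight $w\rho-\rho$. Write $[E]=\sum_w n_w(E)[\Delta_w]$ in $K^0(\DD)$. Fix $h\in\mathfrak h_\RR$ with $\alpha(h)>0$ for all $\alpha\in\Delta^+$, and define
$$Z_\lambda(E)=\sum_{w\in W}n_w(E)\,e^{\langle w\lambda,h\rangle}\qquad(\lambda\in\mathfrak h^*).$$
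For integral $\lambda\in C$, the translation principle gives
\begin{equation}\label{char}
Z_\lambda(L_w)=\operatorname{ch}L(w\lambda-\rho)(e^h)\prod_{\alpha\in\Delta^+}\bigl(e^{\alpha(h)/2}-e^{-\alpha(h)/2}\bigr).
\end{equation}

For $L$ simple put $a(L)=|\Delta^+|-\operatorname{GK}(L)$. Whenever Gelfand-Kirillov dimension is involved we take $h=\check\rho$. We use the following result of Joseph \cite{J1}; see also Section 3 of \cite{N}. As $\tau\to0$,
$$Z_{\tau\lambda}(L)=\tau^{a(L)}p_L(\lambda)+O(\tau^{a(L)+1}),$$
where $p_L$ is a non-zero homogeneous polynomial of degree $a(L)$. For integral $\lambda\in C$, the Bernstein degree of $L(w\lambda-\rho)$ and the Goldie rank of its annihilator both equal $p_{L_w}(\lambda)$, up to positive factors independent of $\lambda$.

Let $\DD_a\subset\DD$ consist of the complexes whose cohomology has only composition factors with $a(L)\geq a$. Put $\CC_a=\DD_a/\DD_{a+1}$. Its standard heart is the subquotient $\OO_0^d$ of \cite{N}, where $d=|\Delta^+|-a$. (We work with this Verdier quotient, while \cite{N} uses $D^b(\OO_0^d)$.) The formula $p_\lambda(E)=\lim_{\tau\to0}\tau^{-a}Z_{\tau\lambda}(E)$ defines a central charge on $\CC_a$.

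In the rest of this section $(\mathcal T,\mathcal A,Y)$ denotes either $(\DD,\OO_0,Z)$ or $(\CC_a,\OO_0^d,p)$.

\subsection{The braid group action}
For a simple reflection $s$, let $\Theta_s$ be the wall-crossing functor and $\Phi_s=\operatorname{Cone}(\mathrm{id}\to\Theta_s)$. The $\Phi_s$ are autoequivalences of $\DD$ which preserve each $\DD_a$ and satisfy the braid relations, and $[\Phi_s\Delta_w]=[\Delta_{ws}]$ (see \cite{MS}, and Section 2.2 of \cite{N}). We have $\Theta_sL_w=0$ if $ws>w$; otherwise $L_w\subset\Theta_sL_w$. For a reduced expression $v=s_1\cdots s_k$ put $\Psi_v=\Phi_{s_1}^{-1}\cdots\Phi_{s_k}^{-1}$. Then $Y_\lambda(\Psi_vE)=Y_{v^{-1}\lambda}(E)$.

Let $V^\circ\subset V$ be the set of points lying on at most one wall.

\begin{lemma}\label{pos}
Let $L\in\mathcal A$ be simple. Then $Y_x(L)>0$ for $x\in C$. Let $x\in V^\circ\cap\overline C$ lie on the wall of $s$. If $\Theta_sL\neq0$, then $Y_x(L)>0$. Otherwise $Y(L)$ vanishes on this wall, and its derivative at $x$ pointing into $C$ is positive.
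\end{lemma}
\begin{proof}
Apply \eqref{char} with $(n\lambda,h/n)$ in place of $(\lambda,h)$. This shows that $Z(L)$ is positive at the rational points of $C$, so $Y(L)\geq0$ on $C$. The Laplacian of $Y(L)$ is $|h|^2Y(L)$ in the first case and $0$ in the second. So $Y(L)>0$ on $C$ by the strong maximum principle.

Next, $Y_\lambda(\Theta_sL)=Y_\lambda(L)+Y_{s\lambda}(L)$. If $\Theta_sL\neq0$, this function is positive on $C$ and on $sC$, and hence at $x$ by the same principle. If $\Theta_sL=0$, then $Y(L)$ is odd under $s$, and Hopf's lemma applies.
\end{proof}

\subsection{Stability conditions}
All our stability conditions \cite{Br} satisfy the support property: $\|E\|\leq M|Y(E)|$ for semistable $E$, where $\|\cdot\|$ is a Euclidean norm on $K^0\otimes\RR$. We write $\phi^\pm(E)$ for the extreme phases of the Harder-Narasimhan (HN) factors of $E$, and $m(E)$ for its mass. These vary continuously, semistability is a closed condition, and stability is an open one. A \emph{lift} of a family of central charges is a continuous family of stability conditions having these charges. Two lifts over a connected set which agree at one point coincide.

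We use the deformation theorem in the following form (\cite[Proposition A.5]{BMS}, \cite{Bay}).

\smallskip
(D) \emph{Let $Q$ be a quadratic form which is non-negative on the semistable objects of $\sigma$. Take a path of central charges starting at that of $\sigma$, such that $Q$ is negative definite on all their kernels. Then the path lifts, and $Q$ stays non-negative on semistable objects.}
\smallskip

Taking $Q=M^2|Y|^2-\|\cdot\|^2$, we see that $\sigma$ can be deformed in a ball of radius $1/M$. So a lift along a half-open path extends to the endpoint if its support constants are bounded.

Let $\mathcal B$ be a heart of finite length whose simple objects have central charges with phases in $(\theta,\theta+1)$. Then there is a stability condition with $\PP(\theta,\theta+1]=\mathcal B$. We say that it is given by the \emph{chart} $(\mathcal B,\theta)$. The simple objects of $\mathcal B$ are then stable.

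\begin{lemma}\label{tilt}
Suppose that $\theta\leq\theta'\leq\theta+1$ and $\mathcal B'\subset\langle\mathcal B[1],\mathcal B\rangle$. Then the charts $(\mathcal B,\theta)$ and $(\mathcal B',\theta')$ agree at any central charge where both are defined.
\end{lemma}
\begin{proof}
The heart $\mathcal B'$ is the tilt of $\mathcal B$ at a torsion pair. Non-zero torsion objects have phase $>\theta'$, and are closed under quotients. Non-zero torsion-free objects have phase $\leq\theta'$, and are closed under subobjects. So $\mathcal B'\subset\PP(\theta',\theta'+1]$, where $\PP$ is the slicing of the first chart. A containment of bounded hearts is an equality.
\end{proof}

\begin{lemma}\label{vary}
Let $\sigma_t$ lift a smooth path $Y_t$, and let $E\neq0$. Then $\phi_t^\pm(E)$ and $\log m_t(E)$ are locally Lipschitz. Almost everywhere,
$$\pi\Bigl|\frac{d}{dt}\phi_t^\pm(E)\Bigr|\leq\sup_F\Bigl|\im\frac{\dot Y_t(F)}{Y_t(F)}\Bigr|,\qquad\Bigl|\frac d{dt}\log m_t(E)\Bigr|\leq\sup_F\Bigl|\frac{\dot Y_t(F)}{Y_t(F)}\Bigr|.$$
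Here $F$ runs over the $\sigma_t$-semistable objects, and in the first bound only over those of phase $\phi_t^\pm(E)$.
\end{lemma}
\begin{proof}
For $t'$ near $t$, the HN factors of $E$ at $t'$, and their own HN factors at $t$, have bounded mass. So only finitely many classes occur. It follows that, for $t'$ close enough to $t$, the HN factors at $t'$ are $\sigma_t$-semistable and refine the HN filtration at $t$. Differentiating their central charges bounds the Dini derivatives as claimed.
\end{proof}

For $x\in vC$, the chart $(\Psi_v\mathcal A,-\frac12)$ is defined at $Y_x$ by Lemma \ref{pos}. We call the resulting stability condition \emph{standard}. The next lemma is a version of the wall-crossing argument in \cite{ABM} and \cite{N}.

\begin{lemma}\label{local}
Let $x_0\in V^\circ$. Then $Y$ has a lift over the regular $\lambda$ near $x_0$ with $\im\lambda\in\overline C$, which is standard at real points. Up to shift, each semistable object $E$ lies in a heart $\Psi_v\mathcal A$ with $x_0\in v\overline C$. Its composition factors $S_j$ there satisfy $\sum_j|Y_\lambda(S_j)|\leq M|Y_\lambda(E)|$, with $M$ independent of $\lambda$ and $E$.
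\end{lemma}
\begin{proof}
This is clear if $x_0$ is regular. Otherwise $x_0$ separates $vC$ from $vsC$, with $vs>v$. After applying $\Psi_v^{-1}$ we may assume that $v=1$, and that $\zeta=\langle\lambda,\check\alpha_s\rangle$ has $\im\zeta\geq0$. By Lemma \ref{pos}, for $L$ simple either $Y_\lambda(L)$ or $Y_\lambda(L)/\zeta$ is close to a positive number. Use the chart $(\mathcal A,-\frac16)$ for $\arg\zeta\in[0,\frac{2\pi}3]$, and the chart $(\Phi_s^{-1}\mathcal A,-\frac56)$ for $\arg\zeta\in[\frac\pi3,\pi]$. They agree on the overlap by Lemma \ref{tilt}. In each chart the simple objects have charges in a sector of angle less than $\pi$, which gives the estimate.
\end{proof}

\begin{definition}
Let $\HH$ be the upper half-plane. A \emph{generic half-plane} is a map $z\mapsto x+zc$, with $c\in C$ and $x+\RR c\subset V^\circ$. Let $z_1,\dots,z_N\in\RR$ be the points mapping to walls, and put $\Pi=\overline\HH\setminus\{z_1,\dots,z_N\}$. A lift over $\Pi$ is \emph{normalized} if it is standard at all real points.
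\end{definition}

Generic pairs $(x,c)$ are dense in $V\times C$. A normalized lift agrees with that of Lemma \ref{local} near each real point, including the $z_j$.

\subsection{Main results}\label{mainres}
We write $\partial_\nu$ for the derivative in the direction $\nu$.

\begin{theorem}\label{A}
Let $L\in\OO_0$ be simple, and let $a=a(L)$. Let $q=p_L$, or let $q=p_L+p_{L'}$ where $L'$ is simple, $a(L')=a$ and $\operatorname{Ext}^1_\OO(L,L')\neq0$. Let $\nu_1,\dots,\nu_k\in C$, with $n=a-k\geq1$, and put $f=\partial_{\nu_1}\cdots\partial_{\nu_k}q$. Then:
\begin{enumerate}
\item $f$ is positive on $C$, and $f^{1/n}$ is concave on $C$.
\item $f\,\partial_\mu\partial_\nu f\leq\partial_\mu f\,\partial_\nu f$ on $C$, for all $\mu,\nu\in C$.
\end{enumerate}
\end{theorem}

\begin{corollary}
The polynomial $p_L$ satisfies the Alexandrov-Fenchel inequalities of the Main Theorem, and is Lorentzian in the variables $x_i=\langle\lambda,\check\alpha_i\rangle$. In particular its monomials are exactly the lattice points of a generalized permutohedron.
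\end{corollary}
\begin{proof}
The inequalities are the case $n=2$ of Theorem \ref{A}(1). That statement also says that $p_L$ is completely log-concave on the positive orthant. By \cite[Section 2]{BH} this is equivalent to being Lorentzian, and it implies that the support is M-convex.
\end{proof}

The characters in a non-integral block depend only on its integral Weyl group \cite{So}. So the same statements hold for the Goldie rank polynomials of all primitive ideals, on the chamber of the integral Weyl group. Part (2) of the theorem is sharper than what \cite{BH} gives for a general Lorentzian polynomial, where a factor $2(1-1/n)$ appears on the right.

\begin{example}
For $\mathfrak{sl}_4$ and $a=2$, the polynomials $p_L$ are multiples of $x_1x_3$ and of $x_2(x_1+x_2+x_3)$. The sum of these two is $(x_1+x_2)(x_2+x_3)$, which is Lorentzian. But the Hessian of $2x_1x_3+x_2(x_1+x_2+x_3)$ has trace $2$ and determinant $-4$, and so has two positive eigenvalues. Thus Theorem \ref{A} is a real constraint on the multiplicities in an associated cycle. $\blacksquare$
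\end{example}

\begin{theorem}\label{B}
Let $L\in\OO_0$ be simple, and let $h$ be any regular dominant element. Then $\partial_\mu\partial_\nu\log Z_\lambda(L)\leq0$ on $C$ whenever $\mu$ and $\nu$ lie in a common closed Weyl chamber. In particular $\log Z_\lambda(L)$ is concave on $C$.
\end{theorem}

Thus, if $\chi_\lambda=\operatorname{ch}L(w\lambda-\rho)(e^h)$, then $\chi_\lambda\chi_\mu\leq\chi_{(\lambda+\mu)/2}^2$ and $\chi_\lambda\chi_{\lambda+\mu+\nu}\leq\chi_{\lambda+\mu}\chi_{\lambda+\nu}$, whenever the weights involved are integral and lie in $C$.

\begin{theorem}\label{Cthm}
On every generic half-plane, $p$ has a normalized lift to $\Stab(\CC_a)$. For $\nu_1,\dots,\nu_k\in C$ with $k<a$, the central charge $Y=\partial_{\nu_1}\cdots\partial_{\nu_k}p$ has a lift over $\HH$. The semistable objects of this lift satisfy $\im\bigl(\partial_\mu Y(E)/Y(E)\bigr)<0$ for all $\mu\in C$.
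\end{theorem}

\section{A maximum principle for semistable objects}\label{maxsec}

\subsection{The interior}

\begin{lemma}\label{max}
Let $Y_z$ and $Y'_z$ be holomorphic families of homomorphisms $K^0\to\mathbb C$ on a plane domain, and let $\sigma_z$ lift $Y_z$. Then
$$u(z)=\sup\Bigl\{\im\frac{Y'_z(E)}{Y_z(E)}\ :\ E\text{ is $\sigma_z$-semistable}\Bigr\}$$
is continuous and subharmonic. Hence so is $\sup_E|Y_z'(E)/Y_z(E)|$.
\end{lemma}
\begin{proof}
Support constants are locally bounded. If $E$ is semistable at $z$, its HN factors at a nearby $z'$ have nearly equal phases. So $Y'_z(E)/Y_z(E)$ is uniformly close to a convex combination of their ratios at $z'$. This proves continuity, for any continuous family.

Take a closed disc $D$, with center $z_0$ and radius $r$. Make it so small that $|Y_z(E)-Y_{z_0}(E)|<\frac12|Y_z(E)|$ whenever $E$ is semistable at some $z\in D$. Suppose that $g$ is harmonic, and that $u\leq g$ holds on $\partial D$ but not on all of $D$. Then for small $\epsilon>0$ the function
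$$f_E(z)=\im\frac{Y'_z(E)}{Y_z(E)}-g(z)+\epsilon(|z-z_0|^2-r^2)$$
is positive for some $E$ at some point of $D$ where $E$ is semistable. Among such $E$, choose one minimizing $|Y_{z_0}(E)|$. This is possible by the support property. Let $z'$ maximize $f_E$ on the compact subset of $D$ where $E$ is semistable. Then $z'\notin\partial D$.

Suppose that $E$ is not stable at $z'$. Then $f_E(z')$ is a convex combination of the values for its stable factors, so one of them, say $F$, has $f_F(z')>0$. The charges $Y_{z_0}$ of these factors make pairwise angles less than $\pi/3$. So $|Y_{z_0}(F)|<|Y_{z_0}(E)|$, contrary to our choice. Thus $E$ is stable at $z'$, and hence near $z'$. But then the strictly subharmonic function $f_E$ has a local maximum at $z'$, which is absurd.
\end{proof}

We will combine this with the Phragm\'en-Lindel\"of theorem. Let $u$ be subharmonic on $\HH$ and bounded above on bounded sets. Suppose that its boundary values are $\leq0$ outside a finite set, and that $\limsup_{z\to\infty}u(z)/|z|\leq A$, with $A\geq0$. Then $u(z)\leq\frac4\pi A\im z$.

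\subsection{The boundary}
Let $Y$ be an entire family of central charges on $\mathfrak h^*$ which is real on $V$. Let $\sigma$ be a lift over an open set $U\subset V^\circ+iC$. Consider the following condition.

\smallskip
(B) \emph{Let $B\subset V^\circ$ and $C'\subset C$ be compact. There is a constant $M$ such that, for all $x\in B$, $c\in C'$ and sufficiently small $\eta>0$, the point $x+i\eta c$ lies in $U$, and the objects semistable there satisfy}
$$\|E\|\leq M\bigl(|Y_x(E)|+|\partial_cY_x(E)|\bigr).$$

Here and below, the threshold for $\eta$ is uniform on $B\times C'$.

\begin{lemma}\label{bdry}
Assume (B). Given $B$ and $C'$, there are $\kappa,M>0$ with the following property. Let $x\in B$ and $c,\mu\in C'$, let $\eta>0$ be small, and let $E$ be semistable at $\lambda=x+i\eta c$. Put $r=\|E\|/|Y_\lambda(E)|$. Then
$$r\leq M/\eta,\qquad\im\frac{\partial_\mu Y_\lambda(E)}{Y_\lambda(E)}\leq\eta\,(M-\kappa r^2).$$
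\end{lemma}
\begin{proof}
We may assume that $C'$ is convex. The first bound follows from (B) and Taylor's formula. Since $Y$ is real on $V$,
\begin{equation}\label{expand}
-\im\bigl(\partial_\mu Y_\lambda\,\overline{Y_\lambda}\bigr)=\eta\bigl(\partial_\mu Y_x\,\partial_cY_x-Y_x\,\partial_c\partial_\mu Y_x\bigr)+O(\eta^3)\|E\|^2,
\end{equation}
where everything is evaluated on $E$. Fix a small $\delta>0$. If $|Y_x(E)|>\delta\|E\|$, then $r$ is bounded, and the second bound follows from \eqref{expand}. So suppose that $|Y_x(E)|\leq\delta\|E\|$. By \eqref{expand}, it suffices to show that $\partial_\mu Y_x(E)\,\partial_cY_x(E)\geq\kappa'\|E\|^2$, with $\kappa'>0$ independent of $\delta$.

Put $c_t=(1-t)c+t\mu$. Act on $\sigma_{x+i\eta c_t}$ by the element of $\widetilde{GL}{}_2^+(\RR)$ which divides imaginary parts by $\eta$. This does not change the semistable objects. The new central charge is
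$$\widetilde Y_t=Y_x+i\,\partial_{c_t}Y_x+O(\eta^2),$$
and its $t$-derivative is $i\,\partial_{\mu-c}Y_x+O(\eta^2)$. By (B) the support constants of this path are bounded. Hence a semistable object of phase $\frac12+\psi$ has phase velocity $O(|\psi|+\eta^2)$.

At $t=0$, after a shift, the phase of $E$ is $\frac12+O(\delta+\eta^2)$. By Lemma \ref{vary} and Gronwall's inequality, the same holds for all HN factors of $E$ at $t=1$. So, for $\delta$ and $\eta$ small, both $\im\widetilde Y_0(E)$ and $\im\widetilde Y_1(E)$ exceed a fixed positive multiple of $\|E\|$. This is what we needed.
\end{proof}

\section{Holomorphic families of stability conditions}\label{families}

\subsection{Gluing}
Put $\|E\|_\lambda=\sum_w|n_w(E)Z_\lambda(\Delta_w)|$. Recall that the Verma modules form a full exceptional collection in $\DD$, and that $\Hom^k(\Delta_v,\Delta_w)\neq0$ forces $v\geq w$ and $k\geq0$. If $v=ws>w$, this space has dimension one for $k=0,1$, and is zero otherwise.

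Partition $W$ into \emph{blocks}: either singletons, or the cosets $\{w,ws\}$ of a fixed simple reflection. The Bruhat order induces a partial order on blocks. Let $\DD^\beta$ be the triangulated subcategory generated by the Verma modules of a block $\beta$.

Bounded t-structures on the $\DD^\beta$ with hearts of finite length glue to one on $\DD$ \cite[Section 1.4]{BBD}. Its aisle is the extension closure of the given aisles, so it is independent of the linear order used to glue. Its heart has finite length. The simple objects of this heart are the intermediate extensions $S^\sharp$ of the simple objects $S$ in the hearts of the blocks. By choosing the linear order suitably, we see that $[S^\sharp]-[S]$ involves only Verma modules from blocks strictly above that of $S$.

We lift the restriction of $Z_\lambda$ to each $\DD^\beta$ as follows. For a singleton, give $\Delta_w$ the phase $\frac1\pi\im\langle w\lambda,h\rangle$. For a coset $w<ws$, write $\langle w\lambda,h\rangle=b+\zeta$ and $\langle ws\lambda,h\rangle=b-\zeta$. Here $\zeta$ is a positive multiple of $\langle\lambda,\check\alpha_s\rangle$. Using the action of $\mathbb C$ on stability conditions, assume that $b=0$.

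For $0<\im\zeta<\pi$ use the chart $(\langle\Delta_w,\Delta_{ws}[1]\rangle,0)$. This heart has one indecomposable object besides its two simple ones, namely the cone of $\Delta_{ws}\to\Delta_w$. The cone is unstable for $\im\zeta>\pi/2$. So the lift continues to all $\im\zeta>\pi/2$, with the shifts of the two Verma modules as its only stable objects. It also extends to real $\zeta\neq0$, where the support constant stays bounded. For $\zeta>0$, its aisle $\PP(\geq0)$ is generated by the two Verma modules.

In either case the stable objects of all blocks have at most $2|W|$ phases modulo $1$. Put $\gamma=1/(5|W|)$. There is always some $\theta$ at distance more than $\gamma$ from these phases, modulo $1$. For such $\theta$, the hearts $\PP^\beta(\theta,\theta+1]$ have finite length, and glue to a heart $\mathcal B_\theta$.

Suppose that for all such $\theta$, and all $S$,
\begin{equation}\label{glue}
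\|[S^\sharp]-[S]\|_\lambda<\gamma\,|Z_\lambda(S)|.
\end{equation}
Then each chart $(\mathcal B_\theta,\theta)$ is defined at $Z_\lambda$. These charts agree by Lemma \ref{tilt}, and each of them remains valid for nearby $\lambda$. So we get a lift of $Z$ on each of the following regions.
\begin{enumerate}
\item[(G1)] The blocks are singletons, and $\im\langle w\lambda-v\lambda,h\rangle>\pi$ whenever $w<v$. Here the relevant shifts of the Verma modules have no morphisms of non-positive degree between them, so $S^\sharp=S$.
\item[(G2)] The blocks are singletons, $\im\lambda$ lies in a given bounded set, and $\re\lambda\in C$ is far enough from the walls.
\item[(G3)] The blocks are cosets of $s$, $\im\lambda$ lies in a given bounded set, and $\langle\lambda,\check\alpha_s\rangle$ lies in a given compact subset of $\overline\HH\setminus\{0\}$. The other simple coroots are large enough on $\re\lambda$.
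\end{enumerate}
Indeed, in (G2) and (G3) only finitely many hearts occur up to shift, and $|Z_\lambda(\Delta_v)/Z_\lambda(S)|\to0$ for $v$ in a block above that of $S$. This gives \eqref{glue}.

The lifts (G2) and (G3) are standard at the real points of $C$. The lifts (G1) and (G2) agree on their overlap. On both of these regions the semistable objects satisfy
\begin{equation}\label{M0}
\|E\|_\lambda\leq M_0|Z_\lambda(E)|,
\end{equation}
with $M_0$ depending only on $W$. Applying $\Psi_v$ transports (G2), (G3) and \eqref{M0} to the other chambers and walls.

\subsection{The whole category}
Fix a generic half-plane. For $\tau>0$ put $Z^\tau_z=Z_{\tau(x+zc)}$. Also put
$$P(z)=\prod_j\frac{z-z_j}{z-z_j+i}.$$

\begin{proposition}\label{whole}
For every $\tau>0$, the charge $Z^\tau$ has a normalized lift over $\Pi$. This lift is continuous in $\tau$, and satisfies \eqref{M0} for $|z|$ large.
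\end{proposition}
\begin{proof}
Choose $R$ so that (G1) holds for $\tau\im z\geq R$. Call $\tau$ \emph{good} if a normalized lift exists. Such a lift agrees with (G2) at the two far ends of the strip $0\leq\tau\im z\leq R+1$, since it does so at real points. It then agrees with (G1) at the far right, and hence on all of $\{\tau\im z\geq R\}$. So it satisfies \eqref{M0} for $|z|$ large.

\emph{Large $\tau$ are good.} Near $z_j$ use the coordinate $\zeta=\tau(z-z_j)$, and transport the wall to the wall of some $s$ bounding $C$. Let $c'$ be the transported direction. Divide the charge of $L_w$ by the value of the charge of $\Delta_w$ at $\zeta=0$. As $\tau\to\infty$, the quotient converges locally uniformly in $\zeta$ to
$$e^{\zeta\langle wc',h\rangle}\quad(ws<w),\qquad e^{\zeta\langle wc',h\rangle}-e^{\zeta\langle wsc',h\rangle}\quad(ws>w).$$
In the second case it vanishes at $\zeta=0$ for every $\tau$. So the charts of Lemma \ref{local} are valid on a punctured half-disc $|\zeta|\leq\epsilon$, with $\epsilon$ independent of large $\tau$.

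Cover the rest of the strip by a region of type (G3) around each of these half-discs, and by regions of type (G2) in between and at the two ends. Each overlap is connected and contains real points. The lift (G3) is standard on the real axis to the right of $z_j$, so it agrees with the lift on the half-disc. It is therefore also standard on the left. Thus all these lifts agree on overlaps, and give a lift on the strip. This lift agrees with (G1) at the far right, and so on the whole band $R\leq\tau\im z\leq R+1$.

\emph{All $\tau$ are good.} Let $J\subset(0,\infty)$ be a compact interval, and let $\tau\in J$ be good. For each $w$, apply Lemma \ref{max} to
$$\sup_E\bigl|P(z)\,n_w(E)Z^\tau_z(\Delta_w)/Z^\tau_z(E)\bigr|.$$
This function is bounded near each real point by Lemma \ref{local}, since $P$ cancels the simple zeros at the $z_j$. It is bounded near infinity by \eqref{M0}. Both bounds are uniform for $\tau\in J$. By the maximum principle, it is bounded on $\Pi$ uniformly for good $\tau\in J$.

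Now choose a compact $D\subset\Pi$, outside the interior of which the lift is given, for all $\tau\in J$, by (G1), (G2) or Lemma \ref{local}. We have just bounded the support constants on $D$. By (D), the lift on $D$ deforms to all $\tau'\in J$ within a fixed distance of $\tau$. The deformed lift agrees with the explicit ones where they overlap, since both are continuous in $\tau'$. So $\tau'$ is good. Starting from large $\tau$, we obtain the proposition.
\end{proof}

\subsection{Passing to the subquotients}
Write $\sigma_z^\tau$ for the lift just constructed.

\begin{lemma}\label{unif}
Let $D\subset\Pi$ be compact. There is $M$ such that, for $z\in D$, $0<\tau\leq1$ and $\sigma_z^\tau$-semistable $E$,
$$\Bigl|\frac{\partial_zZ^\tau_z(E)}{Z^\tau_z(E)}\Bigr|\leq M,\qquad\Bigl|\im\frac{\partial_\tau Z^\tau_z(E)}{Z^\tau_z(E)}\Bigr|\leq M.$$
\end{lemma}
\begin{proof}
Let $E\neq0$ lie in the heart of a chamber. Then $f(\lambda)=Z_{\tau\lambda}(E)$ is a positive solution of $\nabla^2f=\tau^2|h|^2f$ on that chamber. The interior gradient estimate gives $|\nabla f|\leq M(1+1/\varrho)f$, where $\varrho$ is the distance to the walls and $M$ is independent of $\tau$ and $E$. So $\sup_E|P\,\partial_zZ^\tau/Z^\tau|$ is bounded on the real axis, uniformly in $\tau$. For each $\tau$ it is bounded on $\Pi$, by Lemma \ref{local} and \eqref{M0}. The first estimate now follows from Lemma \ref{max}.

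The ratio $\partial_\tau Z^\tau/Z^\tau$ is real on the real axis. It is bounded near each $z_j$ by Lemma \ref{local}, because $z_j$ does not depend on $\tau$. For $|z|$ large, \eqref{M0} bounds it by $M_0\max_w|\langle w(x+zc),h\rangle|$. Apply the Phragm\'en-Lindel\"of theorem to $\sup_E\pm\im(\partial_\tau Z^\tau/Z^\tau)$.
\end{proof}

\begin{proposition}\label{sub}
On every generic half-plane, $p$ has a normalized lift to $\Stab(\CC_a)$.
\end{proposition}
\begin{proof}
Fix a base point in $\Pi$ which maps into $C$, with its standard stability condition. The set $\Pi$ is simply connected, so it suffices to lift every piecewise smooth path $z(t)$ from the base point. The resulting lift is normalized, since Lemma \ref{local} lifts the path along the real axis which avoids each $z_j$ by a small half-circle.

\emph{Step 1.} By Lemmas \ref{vary} and \ref{unif}, masses along the path are comparable to masses at the base point. Thus
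\begin{equation}\label{mass}
m^\tau_{z(t)}(E)\asymp\sum_{j,L}[H^j(E):L]\,\tau^{a(L)},
\end{equation}
with constants independent of $t$, $E$ and $\tau\leq1$. The same lemmas give some $\tau_0$ such that, for all $\tau\leq\tau_0$, the slicing of $\sigma^\tau_{z(t)}$ is within $\epsilon=1/100$ of the slicing $\PP_t$ of $\sigma^{\tau_0}_{z(t)}$. We claim the following.
\begin{enumerate}
\item[(i)] For every $b$, the $\PP_t$-HN factors of an object of $\DD_b$ lie in $\DD_b$.
\item[(ii)] Call $A\in\PP_t(\phi)\cap\DD_a$ \emph{essential} if $A\notin\DD_{a+1}$. Then $p(A)$ is non-zero, its phase is within $\epsilon$ of $\phi$, and $\|A\|\leq M|p(A)|$.
\end{enumerate}
Here $\|\cdot\|$ is a norm on $K^0(\CC_a)\otimes\RR$, and $p$ is evaluated at $x+z(t)c$.

For (i), let $A\in\PP_t(\phi)$ be the top factor of $E\in\DD_b$. Take cohomology with respect to the heart of $\sigma^\tau_{z(t)}$ with phases in $(\phi-\frac12,\phi+\frac12]$. Then $A$ is a subobject of $H^0(E)$. Hence
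$$\cos(\pi\epsilon)\,m^\tau(A)\leq\re\bigl(e^{-i\pi\phi}Z^\tau(A)\bigr)\leq m^\tau(E)=O(\tau^b).$$
So $A\in\DD_b$ by \eqref{mass}, and (i) follows by induction. For (ii), note that $Z^\tau(A)$ has phase within $\epsilon$ of $\phi$, and that $m^\tau(A)\leq2|Z^\tau(A)|$. Divide by $\tau^a$, use \eqref{mass}, and let $\tau\to0$.

\emph{Step 2.} Suppose that $p$ has been lifted to $\bar\sigma_t$ for $t<t_0$, and write $\bar\phi^\pm$ for its extreme phases. Let $\delta(t)$ be the supremum of $|\bar\phi^\pm(A)-\phi|$ over all $\phi$ and all essential $A\in\PP_t(\phi)$. Then $\delta(0)=0$, and $\delta$ is continuous by (i). We show that $\delta(t)\leq1/10$ implies $\delta(t)\leq\epsilon$. It will follow that $\delta\leq\epsilon$ throughout.

Assume that $\delta=\delta(t)\leq1/10$. We first observe:
\begin{enumerate}
\item[(iii)] The essential $\PP_t$-HN factors of any $E\in\DD_a$ have phases in the interval $[\bar\phi^-(E)-\delta,\bar\phi^+(E)+\delta]$.
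\end{enumerate}
Indeed, let $A$ be the top essential factor, of phase $\phi$. In $\CC_a$ we have a triangle $A\to E\to E'$ with $\bar\phi^+(E')\leq\phi+\delta$. The first map is non-zero, since $A$ cannot be a summand of $E'[-1]$. So $\phi-\delta\leq\bar\phi^+(E)$. The other bound is dual.

Now let $A\in\PP_t(\phi)$ be essential, and let $F\to A$ be its top $\bar\sigma_t$-HN factor. Represent this by a morphism in $\DD_a$. By (iii), the essential factors of $F$ and of the cone have phases within $2\delta$ of $\phi$. Pass to the part of $F$ of phase $\geq\phi-2\delta$, and then to its quotient by the part of phase $>\phi+2\delta$, which has no non-zero maps to $A$. This does not change the morphism in $\CC_a$. So we may assume that $F\in\PP_t[\phi-2\delta,\phi+2\delta]$.

Let $N$ and $F'$ be the kernel and the image of $F\to A$ in the heart $\PP_t(\phi-\frac12,\phi+\frac12]$. The HN factors of $N[1]$ are HN factors of the cone, of phase $>\phi+\frac12$. So $N\in\DD_{a+1}$, and $F'\cong F$ in $\CC_a$. Since $F'\subset A$, the essential factors of $F'$ have phases in $[\phi-2\delta,\phi]$. By (ii), $p(F)$ has phase at most $\phi+\epsilon$. Thus $\bar\phi^+(A)\leq\phi+\epsilon$, and dually $\bar\phi^-(A)\geq\phi-\epsilon$.

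\emph{Step 3.} Let $E$ be $\bar\sigma_t$-semistable, with essential factors $A_j$. By (ii) and (iii),
$$\|E\|\leq\sum_j\|A_j\|\leq M\sum_j|p(A_j)|\leq2M|p(E)|.$$
So the support constants are bounded, and the lift extends to $t_0$.
\end{proof}

\section{Proof of main results}\label{proofs}

Let $(\mathcal T,\mathcal A,Y)$ again be either of our two triples. For $x\in V^\circ$ and $c\in C$, Lemma \ref{local} lifts the path $\eta\mapsto x+i\eta c$ for small $\eta>0$. Let $U$ be the set of points $x+ic$ for which this lift extends to $\eta=1$. Then $U$ is open, and we obtain a lift over $U$. By Propositions \ref{whole} and \ref{sub}, $U$ contains the image of $\HH$ in every generic half-plane, and the lift is the normalized one there.

This lift satisfies (B). Indeed, let $x_0\in V^\circ$, and consider the heart of a chamber adjacent to $x_0$. By Lemma \ref{pos}, on each of its simple objects either $Y_{x_0}>0$, or else $Y_{x_0}=0$ and $\partial_cY_{x_0}$ is non-zero with a fixed sign. So the inequality in (B) holds for all objects of that heart, and for all $x$ near $x_0$. Now use Lemma \ref{local}.

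\subsection{Characters}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mu\in C$. On a generic half-plane, the function $\sup_E\im(\partial_\mu Z/Z)$ is subharmonic by Lemma \ref{max}. Its boundary values are $\leq0$ by Lemma \ref{bdry}, and it is bounded at infinity by \eqref{M0}. So it is $\leq0$ everywhere.

Take $x\in vC$. The object $\Psi_vL$ is stable at $x+i\eta c$ for small $\eta$, and its charge at $\lambda$ is $Z_{v^{-1}\lambda}(L)$. Divide our inequality by $\eta$ and let $\eta\to0$. We get
$$\partial_{v^{-1}c}\,\partial_{v^{-1}\mu}\log Z(L)\leq0\quad\text{at }v^{-1}x.$$
Since $v$ is arbitrary and generic pairs $(x,c)$ are dense, the theorem follows.
\end{proof}

\subsection{Differentiating a family}
From now on the category is $\CC_a$, with $a\geq1$, and $U$ is the open set attached to $p$.

\begin{definition}
An \emph{admissible family of degree $n\geq1$} is a real homogeneous polynomial family $Y$ of central charges on $\CC_a$, of degree $n$, together with a lift over $U$ which satisfies (B) and the following condition.

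(P) \emph{For $x\in C$, the charge $Y_x$ is positive on the simple objects of $\OO_0^d$. For $c\in C$ and small $\eta>0$, the lift at $x+i\eta c$ is given by the chart $(\OO_0^d,-\frac12)$.}
\end{definition}

We have just seen that $p$ is admissible of degree $a$.

\begin{proposition}\label{ind}
Let $Y$ be admissible of degree $n$, and let $\nu\in C$.
\begin{enumerate}
\item For compact $B\subset V$ and $C'\subset C$ there is $\epsilon>0$ with the following property. If $x\in B$, $c\in C'$, $0<\eta\leq1$, and $E$ is semistable at $x+i\eta c\in U$, then $\im(\partial_\nu Y(E)/Y(E))\leq-\epsilon\eta$.
\item On a generic half-plane, for every $z_0\in\RR$, the semistable objects satisfy
$$\im\Bigl((z-z_0)^2\,\frac{\partial_cY(E)}{Y(E)}-n(z-z_0)\Bigr)\leq0.$$
\item If $n\geq2$, then $\partial_\nu Y$ has a lift which makes it admissible.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a generic half-plane. We have $Y_{x+zc}=z^nY_{c+x/z}$. So for $|z|\geq R$ the charts $(\OO_0^d,-\frac12+\frac n\pi\arg z)$ define a lift, where $R$ is locally uniform in $(x,c)\in V\times C$. By (P) it is our lift. In this region, the semistable objects thus lie in $\OO_0^d$ up to shift. For non-zero $E\in\OO_0^d$ and $\mu\in C$,
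$$\frac{\partial_\mu Y_{x+zc}(E)}{Y_{x+zc}(E)}=\frac1z\,g_E\Bigl(\frac1z\Bigr),\qquad g_E(0)=\frac{\partial_\mu Y_c(E)}{Y_c(E)}.$$
The functions $g_E$ are holomorphic and uniformly bounded on a fixed disc, and are real on the real axis. Therefore
\begin{equation}\label{infty}
\im\frac{\partial_\mu Y_{x+zc}(E)}{Y_{x+zc}(E)}=-\frac{\im z}{|z|^2}\Bigl(\frac{\partial_\mu Y_c(E)}{Y_c(E)}+O(|z|^{-1})\Bigr),
\end{equation}
uniformly in $E$.

(1) The function $u_\mu=\sup_E\im(\partial_\mu Y/Y)$ is subharmonic and tends to $0$ at infinity. Its boundary values are $\leq0$ by Lemma \ref{bdry}. So $u_\mu\leq0$. Applying \eqref{infty} to a simple object $L$, we get $\partial_\mu Y_c(L)\geq0$ for all $\mu,c\in C$. Now $\nu-tc\in C$ for small $t>0$, so Euler's identity gives
\begin{equation}\label{posder}
\partial_\nu Y_c(L)\geq tn\,Y_c(L)>0.
\end{equation}
Enlarge $R\geq1$ if necessary. By \eqref{infty} and \eqref{posder}, we have $u_\nu\leq-\epsilon\im z$ on the arc $|z|=R$, with $\epsilon>0$ locally uniform in $(x,c)$. By the maximum principle the same holds on the half-disc $|z|\leq R$. This proves (1) for generic $(x,c)$. The general case follows, since $u_\nu$ is continuous on $U$.

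(2) The supremum of the left side over semistable $E$ is subharmonic. It is bounded at infinity, because $g_E(0)=n$ when $\mu=c$. Near a real point write $z-z_0=t+i\eta$ and $\omega=\partial_cY(E)/Y(E)$. Then $|\omega|=O(r)$, with $r$ as in Lemma \ref{bdry}. By that lemma,
\begin{align*}
\im\bigl((z-z_0)^2\omega\bigr)&=t^2\im\omega+2t\eta\re\omega-\eta^2\im\omega\\
&\leq\eta\bigl(Mt^2-\kappa(tr)^2+O(|tr|)+O(1)\bigr),
\end{align*}
and this is at most a constant times $\eta$. So the boundary values are $\leq0$, and the Phragm\'en-Lindel\"of theorem applies.

(3) Put $Y'=\partial_\nu Y$, and fix $\lambda\in U$. By (1) and the support property, there is $\kappa_\lambda>0$ such that the quadratic form
$$Q(E)=-\im\bigl(Y'_\lambda(E)\,\overline{Y_\lambda(E)}\bigr)-\kappa_\lambda\|E\|^2$$
is non-negative on semistable objects. Its first term is $\re(iY'_\lambda\overline{Y_\lambda})$, which is $\leq0$ on the kernel of $(1-t)Y_\lambda+t\,iY'_\lambda$ for $0\leq t\leq1$. So by (D) this path of central charges lifts. Rotate its endpoint, lowering all phases by $\frac12$. We obtain a stability condition with charge $Y'_\lambda$, whose semistable objects still satisfy $Q\geq0$. It depends continuously on $\lambda$.

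Let us check (B). Take $\lambda=x+i\eta c$, with $x$ and $c$ in compact subsets of $V^\circ$ and $C$, and with $\eta$ small. By (1) and Lemma \ref{bdry}, the semistable objects for $Y$ satisfy
$$-\im(Y'/Y)\geq\eta\max(\epsilon,\kappa r^2-M)\geq\kappa'\eta r^2,$$
with $\kappa'>0$ uniform. So we may take $\kappa_\lambda=\kappa'\eta$. By \eqref{expand}, the semistable objects for $Y'$ then satisfy
$$\kappa'\|E\|^2\leq Y'_x(E)\,\partial_cY_x(E)-Y_x(E)\,\partial_cY'_x(E)+O(\eta^2)\|E\|^2.$$
This gives $\|E\|\leq M'(|Y'_x(E)|+|\partial_cY'_x(E)|)$, as required.

Finally, $Y'_x$ is positive on simple objects for $x\in C$, by \eqref{posder}. So for small $\eta$ the whole path from $Y_\lambda$ to $iY'_\lambda$ lies in the chart $(\OO_0^d,-\frac14)$. This proves (P).
\end{proof}

\subsection{Leading coefficient polynomials}

\begin{proof}[Proof of Theorem \ref{Cthm}]
The first statement is Proposition \ref{sub}. By Proposition \ref{ind}(3) and induction, $Y=\partial_{\nu_1}\cdots\partial_{\nu_k}p$ is admissible. The inequality is Proposition \ref{ind}(1).
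\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $Y=\partial_{\nu_1}\cdots\partial_{\nu_k}p$, which is admissible of degree $n$. Then $f$ is the value of $Y$ on the class $[L]$, or on the class $[L]+[L']$. It is positive on $C$ by (P).

Take a generic pair $(x,c)$ with $x\in C$. For small $\eta$, this class is represented by a semistable object at $x+i\eta c$. For $[L]$ this is clear from (P). For $[L]+[L']$, duality in $\OO$ provides non-split extensions in both orders. They remain non-split in $\OO_0^d$, since they have no composition factors of smaller dimension. One of the two is semistable.

Hence the inequalities of Proposition \ref{ind} hold for $f$ at $x+i\eta c$. Divide them by $\eta$ and let $\eta\to0$. Part (1) gives $\partial_c\partial_\nu\log f\leq0$ at $x$, which is the second assertion of the theorem. Part (2) gives
$$z_0^2\,\partial_c^2\log f-2z_0\,\partial_c\log f-n\leq0\qquad\text{for all }z_0\in\RR.$$
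Taking the discriminant, we find that at $x$
$$(n-1)(\partial_cf)^2-nf\,\partial_c^2f\geq0.$$
By continuity these inequalities hold for all $x,c\in C$.

The last expression is a quadratic form in $c$. By Euler's identity it has $x$ in its kernel. Every vector of $V$ is congruent modulo $\RR x$ to an element of $C$, so the form is non-negative on all of $V$. This says that $f^{1/n}$ is concave.
\end{proof}

\section{Further directions}

\subsection{Characteristic $p$}
The central charges in \cite{ABM} are the dimension polynomials of simple modules over $U\mathfrak g$ in characteristic $p$. We expect that these polynomials, once homogenized, satisfy the Alexandrov-Fenchel inequalities on each alcove. We have not proved this. Section \ref{maxsec} applies to any category, but the gluing in Section \ref{families} needs a finite exceptional collection.

\subsection{Weight multiplicities}
Huh, Matherne, M\'esz\'aros and St.\ Dizier \cite{HMMS} conjecture that the normalized character of a simple highest weight module over $\mathfrak{sl}_n$ is Lorentzian. That conjecture fixes the module and varies the weight, while our results vary the module in its translation family, and we do not know how to deduce it. A natural common generalization of the asymptotic statements would be that the multiplicities of representations of a reductive group in a simple equivariant holonomic $D$-module are asymptotically log-concave, whenever they are finite.

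\end{document}
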